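\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ddc}{dd^c}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Amp}{\operatorname{Amp}}
\newcommand{\Ric}{\operatorname{Ric}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\sect}[1]{\stepcounter{section}\bigskip\bigskip\noindent{\bf \thesection. #1}\par\nopagebreak\bigskip}

\begin{document}

\centerline{\bf A FLOW FOR DIFFERENCES OF K\"AHLER CLASSES,}
\centerline{\bf THE TRANSCENDENTAL MORSE INEQUALITY}
\centerline{\bf AND REGULARITY IN BIG CLASSES}

\bigskip\bigskip
\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\bf Abstract.} We study a parabolic equation, modelled on the J-flow, which exists for all time and approximates the Monge--Amp\`ere equation in an arbitrary $(1,1)$ class. It yields the transcendental Morse inequality for a difference of nef classes on every compact K\"ahler manifold, and hence the duality of the pseudoeffective and movable cones. Following Weinkove's method for the J-flow, we bound the second derivatives of the potential by the potential itself and deduce a zero order estimate. This shows that the Calabi--Yau current of a big class is smooth on the ample locus, whether or not the class is nef. It also continues the K\"ahler--Ricci and Chern--Ricci flows past their singular times, smoothly on the ample locus, for as long as the class stays big.

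\sect{Introduction}

Every real $(1,1)$ class on a compact K\"ahler manifold is a difference of two K\"ahler classes. Two K\"ahler classes are also the data of the J-flow, which by a theorem of Chen \cite{Ch} exists for all time, however the classes are placed. Weinkove \cite{W} proved its convergence under a positivity condition. He first bounded the evolving metric by $Ce^{A(\phi-\inf\phi)}$, where $\phi$ is the potential, and then used the shape of this bound to control $\phi$. We apply this scheme to the Monge--Amp\`ere equation in the difference of the two classes.

Our flow is the following. Let $\omega$ and $\chi_0$ be K\"ahler forms on a compact connected manifold $X$ of complex dimension $n$, let $f$ be a smooth function, and write $\ddc=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$. We solve
\begin{equation}\label{model}
\big(\chi_0+\ddc\phi-e^{\dot\phi}\omega\big)^n=e^{\dot\phi+\phi+f}\omega^n,\qquad \phi|_{t=0}=0,
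\end{equation}
with the form in parentheses positive. A stationary point solves a Monge--Amp\`ere equation in the class $[\chi_0]-[\omega]$, but the flow needs no positivity of this class.

We fix some terms. A {\em barrier} for a smooth real $(1,1)$-form $\theta$ is a quasi-plurisubharmonic function $\psi\le0$ which is smooth off a proper analytic set $Z$, tends to $-\infty$ along $Z$, and satisfies $\theta+\ddc\psi\ge\delta\omega$ for some $\delta>0$. We call $\theta$ {\em big} if it has a barrier. Taking regularized maxima, one finds a barrier with smallest possible $Z$. The complement of this set is the {\em ample locus} $\Amp(\theta)$. These definitions make sense when $\omega$ is only Hermitian. For closed $\theta$ they depend only on the class, and they agree with the usual ones by Demailly's regularization theorem \cite{D1,B2}. We write $V_\theta$ for the largest non-positive $\theta$-plurisubharmonic function.

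On a K\"ahler manifold, the volume of a class $\alpha$ is
$$\vol(\alpha)=\sup\Big\{\int_X\Theta_{ac}^n\ \Big|\ \Theta\in\alpha \textrm{ a closed positive current}\Big\},$$
or zero if there is no such current. Here $\Theta_{ac}$ is the absolutely continuous part. Boucksom \cite{B1} showed that $\vol$ is continuous, and is positive exactly on the big classes. Suppose that $\alpha$ is big and $\mu$ is a smooth positive volume form of mass $\vol(\alpha)$. Boucksom, Eyssidieux, Guedj and Zeriahi \cite[Theorem A]{BEGZ} proved that exactly one closed positive current $\Theta\in\alpha$ has non-pluripolar product $\langle\Theta^n\rangle=\mu$. We call it the Calabi--Yau current of $(\alpha,\mu)$.

\bigskip
\noindent
{\bf Main Theorem.} {\it Let $X$ be a compact connected complex manifold of dimension $n$.

\smallskip\noindent
{\rm (a)} If $X$ is K\"ahler and $\alpha,\beta\in H^{1,1}(X,\mathbb R)$ are nef, then
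\begin{equation}\label{morse}
\vol(\alpha-\beta)\ge\alpha^n-n\,\alpha^{n-1}\cdot\beta .
\end{equation}
Moreover every $\alpha\in H^{1,1}(X,\mathbb R)$ satisfies
\begin{equation}\label{converse}
\vol(\alpha)=\inf_{\theta}\int_{\{\theta>0\}}\theta^n,
\end{equation}
where $\theta$ runs over the smooth closed $(1,1)$-forms in $\alpha$.

\smallskip\noindent
{\rm (b)} If $X$ is K\"ahler and $\alpha$ is big, then every Calabi--Yau current in $\alpha$ is a smooth K\"ahler metric on $\Amp(\alpha)$.

\smallskip\noindent
{\rm (c)} Let $\omega_0$ be any Hermitian metric on $X$, with Chern--Ricci form $\Ric(\omega_0)$. Put $\hat\omega_s=\omega_0-s\Ric(\omega_0)$, $s^*=\sup\{s\mid\hat\omega_s\textrm{ is big}\}$ and
$$\mathcal A=\{(x,s)\mid 0\le s<s^*,\ x\in\Amp(\hat\omega_s)\}.$$
There is a unique $\Phi\in C^\infty(\mathcal A)$ such that $\omega(s)=\hat\omega_s+\ddc\Phi>0$,
\begin{equation}\label{crf}
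\frac{\partial\Phi}{\partial s}=\log\frac{\omega(s)^n}{\omega_0^n},\qquad\Phi|_{s=0}=0,
\end{equation}
and $\Phi-V_{\hat\omega_s}$ is bounded on $\mathcal A\cap\{s\le s_1\}$ for each $s_1<s^*$. In particular $\partial_s\omega(s)=-\Ric(\omega(s))$ on $\mathcal A$.}

\bigskip

Inequality (\ref{morse}) was conjectured by Boucksom, Demailly, P\u aun and Peternell \cite[Conjecture 10.1]{BDPP}. Popovici \cite{P}, improving a result of Xiao \cite{X}, showed that $\alpha-\beta$ is big when the right side is positive. Witt Nystr\"om \cite{WN} proved (\ref{morse}) on projective manifolds. Formula (\ref{converse}) was proposed by Demailly \cite{D2}, who proved it for line bundles on projective manifolds.

The validity of (\ref{morse}) on all compact K\"ahler manifolds is known to imply the following statements; see \cite[\S10]{BDPP} and Boucksom's appendix to \cite{WN}. Recall that the movable cone is the closed convex cone spanned by the classes $\pi_*[\omega_1\wedge\dots\wedge\omega_{n-1}]$, where the $\omega_i$ are K\"ahler forms on a modification $\pi:X'\to X$.

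\bigskip
\noindent
{\bf Corollary.} {\it On a compact K\"ahler manifold, the pseudoeffective cone is dual to the movable cone. The volume is of class $C^1$ on the big cone, its differential at $\alpha$ is $n\langle\alpha^{n-1}\rangle$, and $\vol(\alpha)=\langle\alpha^{n-1}\rangle\cdot\alpha$.}

\bigskip

Part (b) was proved in \cite{BEGZ} for classes that are also nef, and the general case was left open there. H\"older continuity of the potential on the ample locus was shown in \cite{DDG}.

As for (c), the classical flow exists exactly as long as $\Amp(\hat\omega_s)=X$ \cite{TZ,TW2}. In the K\"ahler case, Collins and Tosatti \cite{CT} identified the singular set at the first singular time. Song and Tian \cite{ST} continued the flow on projective varieties with rational initial class, using the minimal model program. Weak K\"ahler--Ricci flows in big classes were constructed by T\^o \cite{To} and Dang \cite{Da}. Part (c) gives smoothness, and requires neither birational geometry nor the K\"ahler condition.

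Besides \cite{W}, the closest work in method is that of Fang, Lai, Song and Weinkove \cite{FLSW}, Datar, Mete and Song \cite{DMS} and Liu \cite{L}. It treats singular solutions of the J-equation in semistable and unstable classes, and their approximation by the smooth J-flow. Barriers with poles go back to Tsuji \cite{Ts}, and the real equation $\det(D^2u-u_tI)=f$ to Krylov \cite{K}. The point of the factor $e^{\dot\phi}$ in front of $\omega$ is that its convexity supplies the term needed in the second order estimate.

We do not treat the stronger form of \cite[Conjecture 10.1]{BDPP}, which involves Morse integrals over the points of index at most one, nor its non-K\"ahler case. We make no claim about the metric geometry in (b) and (c) near the complement of the ample locus.

Section 2 contains the second order estimate. Section 3 derives the zero order estimate from it and proves long time existence. The Main Theorem is proved in section 4.

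\sect{Second order estimate}

We treat a version of (\ref{model}) with parameters. Let $\omega$ be a Hermitian metric, with components $g_{i\bar j}$. Let $\theta$ and $\kappa$ be smooth real $(1,1)$-forms with $\theta+\omega>0$ and $\kappa\ge0$, and put $\theta_t=\theta+e^{-t}\kappa$. For $\epsilon,\lambda\in(0,1]$ write
$$\chi=\theta_t+\omega+\ddc\phi,\qquad m=e^{\epsilon\dot\phi},\qquad\eta=\chi-m\omega .$$
The flow is
\begin{equation}\label{flow}
\eta^n=e^{\dot\phi+\lambda\phi+f}\omega^n,\qquad\eta>0,\qquad\phi|_{t=0}=0 .
\end{equation}
We always assume that
\begin{equation}\label{init}
\theta_0^n\le e^f\omega^n\quad\textrm{at every point where }\theta_0>0 .
\end{equation}

If $\chi>0$ has eigenvalues $\chi_i$, then $\prod_i(\chi_i-e^{\epsilon r})$ decreases from $\prod_i\chi_i$ to $0$ as $r$ increases from $-\infty$ to $\epsilon^{-1}\log\min\chi_i$. So (\ref{flow}) determines $\dot\phi$ as a smooth function of $(x,\phi,\chi)$, for every $\chi>0$. The principal part of its linearization is a positive multiple of
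$$L=\Delta_\eta-(1+\epsilon mS)\frac{\partial}{\partial t},\qquad\textrm{where}\quad\Delta_\eta=\tr_\eta\ddc,\quad S=\tr_\eta\omega .$$
Thus the flow is parabolic, and has a smooth solution on a maximal time interval.

Let $\Lambda$ be the largest eigenvalue of $\chi$ with respect to $\omega$. Unless we say otherwise, the constants $A,C,C_0$ depend only on $\omega,\theta,\kappa,f$, on a bound for $\dot\phi|_{t=0}$, and on the constant $\delta$ of the barrier. In particular they do not depend on $t$, nor in any further way on $\epsilon$ and $\lambda$.

\begin{theorem}\label{second}
Let $\psi$ be a barrier for $\theta_T$, smooth on $\Omega=X\setminus Z$. Then at any time $t\le T$ at which the flow exists,
$$\Lambda\le Ce^{Aw},\qquad|\dot\phi|\le C+Aw\qquad\textrm{on }\Omega,$$
where $w=\phi_t-\psi-\inf_\Omega(\phi_t-\psi)$.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{basic}
We have $\dot\phi\le0$, and hence $\phi\le0$ and $m\le1$. With $q(m)=1-m+m\log m\ge0$,
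\begin{equation}\label{evol}
L|\dot\phi|\ge-C_0S,\qquad L\phi=n+|\dot\phi|-\tr_\eta\big(\theta_t+q(m)\omega\big).
\end{equation}
If $S\le K(n+|\dot\phi|)$ at some point, then $|\dot\phi|+\Lambda\le C(K)$ at that point.
\end{lemma}

\begin{proof}
If $\dot\phi>0$ somewhere at $t=0$, then $\theta_0>\eta>0$ and $\eta^n>e^f\omega^n$ there, contrary to (\ref{init}). Differentiating (\ref{flow}) in $t$ gives
\begin{equation}\label{dot}
L\dot\phi=\lambda\dot\phi+e^{-t}\tr_\eta\kappa .
\end{equation}
Since $\kappa\ge0$, the maximum principle keeps $\dot\phi\le0$. The first part of (\ref{evol}) now follows from (\ref{dot}). The second follows from $\ddc\phi=\eta-\theta_t-(1-m)\omega$ and $\epsilon\dot\phi=\log m$.

For the last claim, note that $\eta^n\le Ce^{-|\dot\phi|}\omega^n$. The arithmetic-geometric mean inequality gives $S\ge C^{-1}e^{|\dot\phi|/n}$, so the hypothesis bounds $|\dot\phi|$ and $S$. Finally $\Lambda\le1+S^{n-1}\eta^n/\omega^n$.
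\end{proof}

\begin{lemma}\label{key}
Suppose that $t_0>0$ and $\Lambda(x_0,t_0)\ge1$. Near $(x_0,t_0)$ there is a smooth function $G\le\log\Lambda$ such that, at $(x_0,t_0)$, we have $G=\log\Lambda$ and
$$LG\ge-C_0S-C_0\Lambda^{-1}S^{1/2}|\partial G|_\eta .$$
\end{lemma}

\begin{proof}
Choose holomorphic coordinates in which, at $(x_0,t_0)$, we have $g_{i\bar j}=\delta_{ij}$, the form $\chi$ is diagonal, and $\chi_{1\bar1}=\Lambda$. As in \cite{GL}, a quadratic change of coordinates with bounded coefficients also arranges $\partial_jg_{i\bar i}(x_0)=0$ for all $i,j$. Put $G=\log(\chi_{1\bar1}/g_{1\bar1})$. We compute at $(x_0,t_0)$, and write $\eta_i=\eta_{i\bar i}$.

Apply $\partial_1\partial_{\bar1}$ to $\log\det\eta=\dot\phi+\lambda\phi+f+\log\det g$. Since $\phi_{1\bar1}\ge-C$,
$$\sum_i\frac{\partial_1\partial_{\bar1}\eta_{i\bar i}}{\eta_i}\ge\sum_{i,j}\frac{|\partial_1\eta_{i\bar j}|^2}{\eta_i\eta_j}+\dot\phi_{1\bar1}-C .$$
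By the choice of coordinates and the definition of $m$,
$$\partial_1\partial_{\bar1}\eta_{i\bar i}=\partial_i\partial_{\bar i}\chi_{1\bar1}-\partial_1\partial_{\bar1}m+O(1),\qquad\partial_1\partial_{\bar1}m=\epsilon m\dot\phi_{1\bar1}+\frac{|\partial_1m|^2}{m}.$$
Also $\partial_t\chi_{1\bar1}\le\dot\phi_{1\bar1}$. Keeping only the terms with $j=1$, we obtain
\begin{equation}\label{third}
L\chi_{1\bar1}\ge\sum_i\frac1{\eta_i}\left(\frac{|\partial_1\eta_{i\bar1}|^2}{\eta_1}+\frac{|\partial_1m|^2}{m}\right)-C(S+1).
\end{equation}

Set $b_i=\partial_1\eta_{i\bar1}+\delta_{i1}\partial_1m$. Since $\eta_1+m=\Lambda$, the Cauchy--Schwarz inequality shows that the expression in large parentheses in (\ref{third}) is at least $|b_i|^2/\Lambda$. On the other hand,
$$b_i=\partial_1\chi_{i\bar1}+O(1)=\partial_i\chi_{1\bar1}+O(1)=\Lambda\,\partial_iG+O(1).$$
Therefore
$$L\chi_{1\bar1}\ge\Lambda|\partial G|_\eta^2-CS^{1/2}|\partial G|_\eta-C(S+1).$$
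The lemma follows, because $LG=\Lambda^{-1}L\chi_{1\bar1}-|\partial G|^2_\eta+O(S)$ and $\Lambda^{-1}\le\min(1,S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Fix a time $t_1\le T$, and on $\Omega\times[0,t_1]$ put
$$w=\phi-\psi-\inf_\Omega(\phi_{t_1}-\psi).$$
Since $\phi$ decreases in time, $w\ge0$. Also $w\to+\infty$ along $Z$. As $\theta_t\ge\theta_T$, (\ref{evol}) gives
\begin{equation}\label{Lw}
Lw\le n+|\dot\phi|-\delta S .
\end{equation}
Let $A=\max\{1,(C_0+2)/\delta\}$ and consider
$$Q=\log\Lambda-Aw+e^{-w}.$$
The last term absorbs the torsion, as in Phong and Sturm \cite{PS}.

The function $Q$ attains its maximum at a point $(x_0,t_0)\in\Omega\times[0,t_1]$. We claim that $Q\le C$ there. We may assume that $t_0>0$ and $\Lambda(x_0,t_0)\ge1$. With $G$ as in Lemma \ref{key}, the function $G-Aw+e^{-w}$ has a local maximum at this point. Hence $\partial G=(A+e^{-w})\partial w$, and
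\begin{align*}
0&\ge LG-(A+e^{-w})Lw+e^{-w}|\partial w|_\eta^2\\
&\ge2S-(A+1)(n+|\dot\phi|)-C_0(A+1)\Lambda^{-1}S^{1/2}|\partial w|_\eta+e^{-w}|\partial w|^2_\eta\\
&\ge\big(2-C_0^2(A+1)^2e^w\Lambda^{-2}\big)S-(A+1)(n+|\dot\phi|).
\end{align*}
If $\Lambda^2\le C_0^2(A+1)^2e^w$, then $Q\le C$ because $A\ge1$. Otherwise $S\le(A+1)(n+|\dot\phi|)$, and $\Lambda\le C$ by Lemma \ref{basic}. This proves the claim, and with it the first estimate.

For the second, take a maximum point of $|\dot\phi|-Aw$. If it occurs at a positive time, then (\ref{evol}) and (\ref{Lw}) give $S\le A(n+|\dot\phi|)$ there. So $|\dot\phi|\le C$ at this point in either case, and $|\dot\phi|-Aw\le C$ everywhere.
\end{proof}

\sect{Zero order estimate and long time existence}

As in \cite{W}, the form of the second order estimate forces a bound on the potential. We pass through the measure of a sublevel set, as in \cite{TW1}.

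\begin{theorem}\label{zero}
Under the hypotheses of Theorem \ref{second},
$$\phi_t-\sup_X\phi_t\ge\psi-C,\qquad\Lambda\le Ce^{-A\psi},\qquad|\dot\phi|\le C-A\psi .$$
\end{theorem}

\begin{proof}
Fix $t$, and let $I=\inf_\Omega(\phi_t-\psi)$ and $w=\phi_t-\psi-I$. Since $\ddc w\le\chi$, Theorem \ref{second} gives $\tr_\omega\ddc w\le C$ on the set $E=\{w<1\}$.

Fix a smooth convex non-increasing function $\zeta$ with $\zeta(0)=1$ and $\zeta=0$ on $[1,\infty)$. Then $u=\zeta(w)$ extends smoothly by zero to $X$. It has maximum $1$ and satisfies $\tr_\omega\ddc u\ge-C$. Apply the local maximum principle \cite[Theorem 9.20]{GT} on a coordinate ball of radius $r$ about a maximum point. This gives
$$1\le Cr^{-2n}\int_Xu\,\omega^n+Cr^2 .$$
Choosing $r$ small, we find $\int_E\omega^n\ge C^{-1}$.

Since $\ddc\phi_t\ge-C\omega$, compactness of normalized quasi-plurisubharmonic functions gives $\int_X(\sup\phi_t-\phi_t)\omega^n\le C$. On $E$ we have $\phi_t\le I+1$, because $\psi\le0$. It follows that $\sup\phi_t-I\le C$. This proves the first inequality and shows that $w\le C-\psi$. The other two now follow from Theorem \ref{second}.
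\end{proof}

Higher derivatives are controlled by the following local statement.

\begin{lemma}\label{higher}
Let $U'\Subset U\subset X$ be open. Suppose that $\phi$ is smooth and satisfies the equation in (\ref{flow}), with $\eta>0$ and $|\phi|+|\dot\phi|+\Lambda\le K$, on $U\times[t_0-\tau,t_0]$. Then $S$ and all space-time derivatives of $\phi$ are bounded on $U'\times[t_0-\tau/2,t_0]$. The bounds depend on $K,\tau,U,U'$, the order and $\omega,\theta,\kappa,f$, but not on $\epsilon$, $\lambda$ or $t_0$.
\end{lemma}

\begin{proof}
The form $\eta$ is bounded above and its determinant is bounded below, so it is uniformly equivalent to $\omega$. Thus (\ref{dot}) is uniformly parabolic with bounded right side. The Krylov--Safonov theorem gives an interior H\"older bound for $\dot\phi$.

At a fixed time the equation reads $(\sigma+\ddc\phi)^n=e^h\omega^n$. Here $\sigma=\theta_t+(1-m)\omega$ and $h=\dot\phi+\lambda\phi+f$ are bounded in a H\"older norm, while $\phi$ and $\ddc\phi$ are bounded. Under these conditions \cite[Theorem 1.2]{TWWY} gives an interior $C^{2,\gamma}$ bound for some $\gamma>0$. Interpolating with the bound on $\dot\phi$, we see that the second derivatives are H\"older continuous in time as well. So $L$ has H\"older coefficients, and we conclude by differentiating the equation and applying the Schauder estimates repeatedly.
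\end{proof}

\begin{theorem}\label{exist}
The flow (\ref{flow}) exists for all time, whether or not a barrier exists.
\end{theorem}

\begin{proof}
In this proof constants may depend on $\epsilon$. Suppose that the maximal time $T$ is finite. Since $q(m)\to1$ as $m\to0$, there are $m_0,\delta_0>0$ such that $\theta_t+q(m)\omega\ge\delta_0\omega$ whenever $m\le m_0$. Put $A_0=(C_0+1)/\delta_0$.

Consider a maximum point of $|\dot\phi|-A_0\phi$ on $X\times[0,t]$. Either it occurs at time zero, or $m\ge m_0$ there, or (\ref{evol}) gives $S\le A_0(n+|\dot\phi|)$ there. In each case $|\dot\phi|\le C$ at this point. Hence
$$\sup_X|\dot\phi_t|\le C+A_0\sup_X|\phi_t| .$$
By Gronwall's inequality, $\phi$ and $\dot\phi$ are bounded on $X\times[0,T)$. In particular $m\ge m_1>0$.

Next let $K=C_0/(\epsilon m_1)$. Suppose that the maximum of $\log\Lambda-Kt$ over a compact time interval $[0,t_1]$ occurs at a positive time, at a point where $\Lambda\ge1$. The function $G$ of Lemma \ref{key} has $\partial G=0$ there, so
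$$0\ge L(G-Kt)\ge-C_0S+K(1+\epsilon m_1S)>0,$$
which is absurd. Thus $\Lambda$ is bounded on $X\times[0,T)$. By Lemma \ref{higher} the solution extends smoothly to time $T$, with $\chi\ge m_1\omega$. It therefore continues beyond $T$.
\end{proof}

\sect{Proof of the Main Theorem}

For parts (a) and (b), let $\omega$ be K\"ahler, let $\theta$ be closed with $\theta+\omega>0$, and take $\kappa=0$ and $\epsilon=1$. Condition (\ref{init}) holds once a large constant is added to $f$. Note that $\dot\phi|_{t=0}$ does not depend on $\lambda$.

We use the known inequality
\begin{equation}\label{weak}
\vol([\vartheta])\le\int_{\{\vartheta>0\}}\vartheta^n
\end{equation}
for smooth closed real $(1,1)$-forms $\vartheta$. It is trivial unless $\vartheta$ is big. In that case the Monge--Amp\`ere measure of $V_\vartheta$ has mass $\vol([\vartheta])$ \cite{BEGZ}. By \cite{Be,DT} this measure is at most $\vartheta^n$ restricted to $\{V_\vartheta=0\}$, a set on which $\vartheta\ge0$.

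\begin{lemma}\label{limit}
Write $\vartheta_t=\theta+\ddc\phi_t$. Then
\begin{equation}\label{chain}
\vol([\theta])\le\int_{\{\vartheta_t>0\}}\vartheta_t^n\le\int_X\eta^n\le\int_Xe^{\lambda\phi_t+f}\omega^n,
\end{equation}
and the last integral decreases to $\vol([\theta])$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Since $\dot\phi\le0$, we have $\vartheta_t\le\eta$, and (\ref{chain}) follows from (\ref{weak}) and (\ref{flow}). The $(\theta+\omega)$-plurisubharmonic functions $\phi_t$ decrease to a limit $\phi_\infty$. It remains to show that
\begin{equation}\label{goal}
\int_Xe^{\lambda\phi_\infty+f}\omega^n\le\vol([\theta]).
\end{equation}

This is clear if $\phi_\infty\equiv-\infty$. Otherwise $\phi_t\to\phi_\infty$ in $L^1$, and
$$\int_0^\infty\!\!\int_X|\dot\phi|\,\omega^n\,dt=\int_X|\phi_\infty|\,\omega^n<\infty .$$
So there are times $t_j\to\infty$ along which $\dot\phi\to0$ almost everywhere. Along this sequence $m\to1$ boundedly, and $\eta$ converges weakly to $\Theta=\theta+\ddc\phi_\infty$. Hence $\Theta$ is a closed positive current in $[\theta]$.

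In a coordinate chart, let $(h^{i\bar j})$ be a constant positive Hermitian matrix of determinant one. Then
$$h^{i\bar j}\eta_{i\bar j}\ge n\big(e^{\dot\phi+\lambda\phi+f}\det g\big)^{1/n}.$$
In the limit, $h^{i\bar j}\Theta_{i\bar j}\ge n(e^{\lambda\phi_\infty+f}\det g)^{1/n}$ as measures, so the same holds almost everywhere for $\Theta_{ac}$. Minimizing over a countable dense set of matrices $h$ gives $\Theta_{ac}^n\ge e^{\lambda\phi_\infty+f}\omega^n$. This proves (\ref{goal}).
\end{proof}

\begin{proof}[Proof of (a)]
Any closed $\theta$ satisfies $\theta+\omega>0$ for a large enough K\"ahler form $\omega$. So (\ref{converse}) follows from (\ref{weak}) and Lemma \ref{limit}.

By continuity of the volume, it suffices to prove (\ref{morse}) for K\"ahler classes $\alpha=[\chi_0]$ and $\beta=[\omega]$. Run the flow with $\theta=\chi_0-\omega$. Then $\chi$ is a K\"ahler form in $\alpha$ whose eigenvalues satisfy $\chi_i>m$, and $0<m\le1$. Therefore
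$$\eta^n=\chi^n\prod_i\Big(1-\frac m{\chi_i}\Big)\ge\chi^n\Big(1-\sum_i\frac m{\chi_i}\Big)\ge\chi^n-n\,\chi^{n-1}\wedge\omega .$$
Thus $\int_X\eta^n\ge\alpha^n-n\,\alpha^{n-1}\cdot\beta$ for every $t$. By Lemma \ref{limit}, the left side tends to $\vol(\alpha-\beta)$.
\end{proof}

\begin{proof}[Proof of (b)]
Take $\theta\in\alpha$ and a barrier $\psi$ that is smooth on $\Omega=\Amp(\alpha)$. Choose $f$ satisfying (\ref{init}) so that $e^f\omega^n$ is a constant multiple of $\mu$. Since $\vol(\alpha)>0$, (\ref{chain}) gives
$$-C\le\lambda\sup_X\phi_t\le0 .$$

Fix $\lambda$. By Theorem \ref{zero} and Lemma \ref{higher}, $\phi$ and all its space-time derivatives are bounded on compact subsets of $\Omega$, uniformly for $t\ge1$. Being monotone, $\phi_t$ converges in $C^\infty_{\rm loc}(\Omega)$, and $\dot\phi\to0$ there. Put
$$u_\lambda=\lim_{t\to\infty}\big(\phi_t-\sup_X\phi_t\big),\qquad c_\lambda=\lim_{t\to\infty}\lambda\sup_X\phi_t\in[-C,0].$$
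Then on $\Omega$,
$$(\theta+\ddc u_\lambda)^n=e^{\lambda u_\lambda+c_\lambda+f}\omega^n,$$
and this measure has mass $\vol(\alpha)$ by Lemma \ref{limit}. Theorem \ref{zero} gives
$$\psi-C\le u_\lambda\le0,\qquad0<\theta+\ddc u_\lambda\le Ce^{-A\psi}\omega,$$
with constants independent of $\lambda$.

Now $u_\lambda$ is a stationary solution on $\Omega$ of the equation in (\ref{flow}), with $f$ changed by the bounded constant $c_\lambda$. By Lemma \ref{higher}, there is a sequence $\lambda\to0$ along which $c_\lambda\to c$ and $u_\lambda\to u$ in $C^\infty_{\rm loc}(\Omega)$. The form $\Theta=\theta+\ddc u$ is K\"ahler on $\Omega$ and satisfies $\Theta^n=e^{c+f}\omega^n$. By dominated convergence this measure has mass $\vol(\alpha)$, so it equals $\mu$.

Since $u\le0$, it extends to a $\theta$-plurisubharmonic function on $X$. Non-pluripolar products put no mass on $X\setminus\Omega$, so $\langle\Theta^n\rangle=\mu$ on $X$. By uniqueness, $\Theta$ is the Calabi--Yau current.
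\end{proof}

\begin{proof}[Proof of (c)]
The statement is unchanged if $\omega_0$ and $\Phi(s)$ are replaced by $k\omega_0$ and $k\Phi(s/k)$, for $k>0$. So we may assume that $\kappa=\omega_0+\Ric(\omega_0)$ is positive. Take $\theta=-\Ric(\omega_0)$ and $\lambda=1$. Let $\omega$ be a multiple of $\omega_0$ with $\theta+\omega>0$, and define $f$ by $e^f\omega^n=\omega_0^n$. Then $\theta_0=\omega_0$, and $\hat\omega_s=e^t\theta_t$ for $s=e^t-1$. The substitution
$$\Phi=e^t\varphi+n\int_0^s\log(1+r)\,dr$$
turns (\ref{crf}) into
\begin{equation}\label{normal}
(\theta_t+\ddc\varphi)^n=e^{\dot\varphi+\varphi}\omega_0^n,\qquad\varphi|_{t=0}=0 .
\end{equation}
We use $t$ as the time variable on $\mathcal A$, and write $T^*=\log(1+s^*)$, $\Omega_t=\Amp(\theta_t)$ and $V_t=V_{\theta_t}$. A barrier for $\theta_T$ is also one at all earlier times and at slightly later ones. So $\mathcal A$ is the union of the relatively open sets $\Omega_T\times[0,T)$, for $T<T^*$.

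Let $\phi^\epsilon$ be the solution of (\ref{flow}). It exists for all time, and $\dot\phi^\epsilon|_{t=0}=0$.

\medskip\noindent
{\it Existence.} By Theorem \ref{zero}, on $\Omega_T\times[0,T]$ we have
$$|\dot\phi^\epsilon|\le C-A\psi,\qquad|\phi^\epsilon|\le t(C-A\psi),\qquad\Lambda\le Ce^{-A\psi},$$
uniformly in $\epsilon$. By Lemma \ref{higher}, along a sequence $\epsilon\to0$ the $\phi^\epsilon$ converge locally smoothly on $\mathcal A\cap\{t>0\}$ to a function $\varphi$. Since $e^{\epsilon\dot\phi^\epsilon}\to1$ locally uniformly, $\varphi$ satisfies the equation in (\ref{normal}) with $\theta_t+\ddc\varphi>0$.

For small $T$ we can take $\psi=0$, so that $|\varphi|\le Ct$ on $X$. By the maximum principle $\varphi$ agrees for a short time with the classical solution. Hence it is smooth up to $t=0$.

\medskip\noindent
{\it Comparison with $V_t$.} Each $\varphi_T$ is non-positive and extends to a $\theta_T$-plurisubharmonic function on $X$, so $\varphi_T\le V_T$. For a lower bound, fix $T\in(0,T^*)$ and put
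$$a(t)=\frac{1-e^{-t}}{1-e^{-T}},\qquad b(t)=\int_0^t\big(1-n\log(1-a(r))\big)\,dr .$$
Then $\theta_t=a\theta_T+(1-a)\omega_0$. Since $1-a\ge e^{-T}(T-t)/T$, we have $b(T)\le T+nT(T+1)$.

We claim that $H=\phi^\epsilon-aV_T+b$ is non-negative on $X\times(0,T)$. It is lower semicontinuous and at least $\phi^\epsilon$, which tends to zero uniformly as $t\to0$. So if the claim fails, $H$ attains a negative minimum on $X\times(0,T']$ for some $T'<T$. At the minimum point, $\phi^\epsilon/a$ touches $V_T$ from above up to a constant, whence $a\theta_T+\ddc\phi^\epsilon\ge0$. It follows that $\eta\ge(1-a)\omega_0$, and so
$$\dot\phi^\epsilon\ge\dot\phi^\epsilon+\phi^\epsilon\ge n\log(1-a).$$
As $V_T\le0$, this gives $\partial_tH\ge1$ at the minimum, a contradiction. Letting $t\to T$ and then $\epsilon\to0$, we conclude that
$$V_T-T-nT(T+1)\le\varphi_T\le V_T .$$

\medskip\noindent
{\it Uniqueness.} Let $\varphi$ and $\varphi'$ be two solutions of the stated kind. Fix $T<T^*$ and a barrier $\psi$ for $\theta_T$ that is smooth on $\Omega_T$. For small $\gamma>0$, the function $\psi'=(1+\gamma)\psi$ is still a barrier, with some constant $\delta'$. For $\sigma\in(0,1)$, consider
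$$H=\varphi-(1-\sigma)\varphi'-\sigma\psi'\qquad\textrm{on }\Omega_T\times[0,T].$$
Since $V_t\ge\psi$, the function $H+\sigma\gamma\psi$ is bounded below. Hence $H$ attains its minimum, and $H\ge0$ at $t=0$.

If the minimum occurs at a positive time, then at that point
$$\dot\varphi\le(1-\sigma)\dot\varphi',\qquad\theta_t+\ddc\varphi\ge(1-\sigma)(\theta_t+\ddc\varphi')+\sigma\delta'\omega .$$
Concavity of $\log\det$ and (\ref{normal}) give $\dot\varphi+\varphi\ge(1-\sigma)(\dot\varphi'+\varphi')-C\sigma$, with $C$ independent of $\sigma$. So $H\ge-C\sigma$ at the minimum, and therefore everywhere. Letting $\sigma\to0$ gives $\varphi\ge\varphi'$, and equality follows by symmetry. This finishes the proof of the Main Theorem.
\end{proof}

\begin{thebibliography}{TWWY}
\small

\bibitem[Be]{Be} R. Berman, {\em From Monge--Amp\`ere equations to envelopes and geodesic rays in the zero temperature limit}, Math. Z. 291 (2019).

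\bibitem[B1]{B1} S. Boucksom, {\em On the volume of a line bundle}, Internat. J. Math. 13 (2002).

\bibitem[B2]{B2} S. Boucksom, {\em Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[BEGZ]{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj and A. Zeriahi, {\em Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).

\bibitem[Ch]{Ch} X. X. Chen, {\em A new parabolic flow in K\"ahler manifolds}, Comm. Anal. Geom. 12 (2004).

\bibitem[CT]{CT} T. Collins and V. Tosatti, {\em K\"ahler currents and null loci}, Invent. Math. 202 (2015).

\bibitem[Da]{Da} Q.-T. Dang, {\em Pluripotential Monge--Amp\`ere flows in big cohomology classes}, J. Funct. Anal. 282 (2022).

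\bibitem[DMS]{DMS} V. Datar, R. Mete and J. Song, {\em Minimal slopes and bubbling for complex Hessian equations}, arXiv:2312.03370.

\bibitem[D1]{D1} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[D2]{D2} J.-P. Demailly, {\em A converse to the Andreotti--Grauert theorem}, Ann. Fac. Sci. Toulouse Math. 20 (2011).

\bibitem[D+]{DDG} J.-P. Demailly, S. Dinew, V. Guedj, H. H. Pham, S. Ko\l odziej and A. Zeriahi, {\em H\"older continuous solutions to Monge--Amp\`ere equations}, J. Eur. Math. Soc. 16 (2014).

\bibitem[DT]{DT} E. Di Nezza and S. Trapani, {\em Monge--Amp\`ere measures on contact sets}, Math. Res. Lett. 28 (2021).

\bibitem[FLSW]{FLSW} H. Fang, M. Lai, J. Song and B. Weinkove, {\em The J-flow on K\"ahler surfaces: a boundary case}, Anal. PDE 7 (2014).

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, {\em Elliptic partial differential equations of second order}, Springer, 2001.

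\bibitem[GL]{GL} B. Guan and Q. Li, {\em Complex Monge--Amp\`ere equations and totally real submanifolds}, Adv. Math. 225 (2010).

\bibitem[K]{K} N. V. Krylov, {\em Sequences of convex functions and estimates of the maximum of the solution of a parabolic equation}, Siberian Math. J. 17 (1976).

\bibitem[L]{L} J. Liu, {\em The J-equation at the birational minimal slope}, arXiv:2609.28411.

\bibitem[PS]{PS} D. H. Phong and J. Sturm, {\em The Dirichlet problem for degenerate complex Monge--Amp\`ere equations}, Comm. Anal. Geom. 18 (2010).

\bibitem[P]{P} D. Popovici, {\em Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).

\bibitem[ST]{ST} J. Song and G. Tian, {\em The K\"ahler--Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[TZ]{TZ} G. Tian and Z. Zhang, {\em On the K\"ahler--Ricci flow on projective manifolds of general type}, Chinese Ann. Math. Ser. B 27 (2006).

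\bibitem[To]{To} T. D. T\^o, {\em Convergence of the weak K\"ahler--Ricci flow on manifolds of general type}, Int. Math. Res. Not. (2021).

\bibitem[TWWY]{TWWY} V. Tosatti, Y. Wang, B. Weinkove and X. Yang, {\em $C^{2,\alpha}$ estimates for nonlinear elliptic equations in complex and almost complex geometry}, Calc. Var. Partial Differential Equations 54 (2015).

\bibitem[TW1]{TW1} V. Tosatti and B. Weinkove, {\em Estimates for the complex Monge--Amp\`ere equation on Hermitian and balanced manifolds}, Asian J. Math. 14 (2010).

\bibitem[TW2]{TW2} V. Tosatti and B. Weinkove, {\em On the evolution of a Hermitian metric by its Chern--Ricci form}, J. Differential Geom. 99 (2015).

\bibitem[Ts]{Ts} H. Tsuji, {\em Existence and degeneration of K\"ahler--Einstein metrics on minimal algebraic varieties of general type}, Math. Ann. 281 (1988).

\bibitem[W]{W} B. Weinkove, {\em On the J-flow in higher dimensions and the lower boundedness of the Mabuchi energy}, J. Differential Geom. 73 (2006).

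\bibitem[WN]{WN} D. Witt Nystr\"om, {\em Duality between the pseudoeffective and the movable cone on a projective manifold}, with an appendix by S. Boucksom, J. Amer. Math. Soc. 32 (2019).

\bibitem[X]{X} J. Xiao, {\em Weak transcendental holomorphic Morse inequalities on compact K\"ahler manifolds}, Ann. Inst. Fourier 65 (2015).

\end{thebibliography}

\end{document}
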